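\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ind}[1]{\mathrel{\downarrow_{#1}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\trdeg}{tr.deg}

\begin{document}
\title[On abstract isomorphisms of automorphism groups]
{On abstract isomorphisms of automorphism groups of saturated structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Suppose that $G$ is the automorphism group of a saturated
model, of cardinality $\lambda>|T|$, of an arbitrary complete theory $T$.
Working in ZFC, we
\begin{itemize}
\item show that a single product of five pointwise stabilizers contains
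the stabilizers of all elementary submodels;
\item deduce that any abstract isomorphism between two such groups is a
homeomorphism for Lascar's topology (Lascar obtained this when
$\lambda=\mu^+=2^{\mu}$ and there are saturated models of cardinality $\mu$);
\item show that any isomorphism between the automorphism groups of two
uncountable algebraically closed fields is induced by a field isomorphism.
\end{itemize}
In particular, every automorphism of $\Aut({\mathbb C})$ is inner. This
removes the continuum hypothesis from a theorem of Evans and Lascar.
\end{abstract}
\maketitle

Fix a complete first-order theory $T$ and a saturated model $M$ of $T$ of
cardinality $\lambda>|T|\ge\aleph_0$. The field ${\mathbb C}$ is the basic example.

How much of $M$ is remembered by the abstract group $G=\Aut(M)$? This
{\sl reconstruction problem} is the theme of Lascar's survey \cite{icm}. It has
two halves: to recover from $G$ the topology given by the finite subsets of
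$M$, and then to recover $M$ from the topological group.

The first half was solved in \cite{petit}, cf. \cite[\S5]{icm}, under the
assumption that $\lambda=\mu^+=2^{\mu}$ and $T$ has a saturated model of
cardinality $\mu$. This excludes all limit cardinals, and it covers
${\mathbb C}$ only under the continuum hypothesis. Even under that hypothesis
it excludes the saturated real closed field of cardinality $\aleph_1$. We solve
the first half for all $T$ and all $\lambda>|T|$, and then the whole problem
for uncountable algebraically closed fields.

The idea comes from Rovinsky's paper \cite{max}. He shows there that the groups
fixing two algebraically closed subfields, one of them of finite transcendence
degree over their intersection, generate a dense subgroup of the group fixing
the intersection \cite[Proposition 2.5]{max}. From this he reads off the
subfields from the topological group. We apply the same principle one stage
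earlier, to read off the topology from the abstract group. Stabilizers of large
sets are detected by the index, and the stabilizer of a finite set is generated
by two of them. If the length of the words is bounded, one can then use the
compactness theorem in any other saturated structure with the same group.

The results are stated in \S\ref{results}. In \S\ref{generation} we prove the
generation principle, with a bound, for an arbitrary theory. The topology is
recovered in \S\ref{finite}, and fields are treated in \S\ref{fields}. An
auxiliary statement on subgroups of small index is postponed to \S\ref{index}.

\section{Topology of $G$} \label{results}
A set is {\sl small} if its cardinality is less than $\lambda$. Types over small
sets in a small number of variables are realized in $M$, and elementary maps
between small sets extend to elements of $G$. We use both facts without comment.
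A {\sl submodel} is a small elementary submodel of $M$. The algebraic closure of
$A$ in $M^{\rm eq}$ is denoted by $\overline{A}$.

For a small set $A$ let $G_A$ be its pointwise stabilizer, and set
$$W_A:=\bigcup_{K\supseteq A}G_K,\qquad G_A^{\circ}:=\langle W_A\rangle,$$
where $K$ runs over the submodels. Thus $G^{\circ}_A$ is the group of strong
automorphisms over $A$ of \cite{cat}; it is normal in $G_A$. The subgroups
$G_c^{\circ}$ for finite $c\subset M$ form a base of neighbourhoods of $1$ for
{\sl Lascar's topology}, denoted by ${\mathcal T}_a$ in \cite{icm}.

\begin{theorem} \label{main} Let $M$ and $M'$ be saturated models of complete
theories $T$ and $T'$, with $|M|>|T|$ and $|M'|>|T'|$. If
$\varphi:\Aut(M)\to\Aut(M')$ is an isomorphism of abstract groups then
$|M|=|M'|$ and $\varphi$ is a homeomorphism for Lascar's topologies.
\end{theorem}

{\sc Remark.} If $T$ has definable Skolem functions (real closed fields,
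arithmetic) then $G^{\circ}_c=G_c$, so Lascar's topology is that of pointwise
convergence. In general the latter cannot be recovered. If $T$ describes
countably many disjoint two-element predicates then
$G={\rm Sym}(\lambda)\times({\mathbb Z}/2)^{\omega}$, and the second factor has
discontinuous automorphisms.

\vspace{2mm}

For a field extension $F|k$ write $G_{F|k}$ for its automorphism group.

\begin{theorem} \label{main-fields} Let $F,F'$ be uncountable algebraically
closed fields, and $k\subset F$, $k'\subset F'$ be subfields with $|k|<|F|$,
$|k'|<|F'|$. Any isomorphism of abstract groups $G_{F|k}\to G_{F'|k'}$ has the
form $g\mapsto\vartheta g\vartheta^{-1}$ for a field isomorphism
$\vartheta:F\to F'$. It identifies the perfect closures of $k$ and $k'$. It is
unique in characteristic zero, and unique up to a power of Frobenius otherwise.
\end{theorem}

Taking for $k=k'$ the prime field, we get the following.

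\begin{corollary} All automorphisms of $\Aut(F)$ are inner, for any uncountable
algebraically closed field $F$. In characteristic zero the centre of $\Aut(F)$
is trivial, so this group is complete. \qed \end{corollary}

For $F={\mathbb C}$ this is the theorem of Evans and Lascar \cite{el}, who treat
bicontinuous automorphisms and use the continuum hypothesis to pass to arbitrary
ones. I know of no earlier proof in ZFC.

Our starting point is the following tool.

\begin{proposition} \label{small} Let $H$ be a subgroup of $G$ of index at most
$\lambda$. \begin{enumerate}
\item $H$ contains $G_B$ for some small $B$.
\item If $\lambda$ is singular and $M$ is the union of an increasing chain of
subsets $X_{\alpha}$, $\alpha<\lambda$, then $H$ contains $G^{\circ}_B$ for some
small $B$ lying in one of the $X_{\alpha}$. \end{enumerate} \end{proposition}

Part (1) is due to Lascar and Shelah \cite{ls} when $\lambda^{<\lambda}=\lambda$.
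Otherwise, and in particular when $\lambda$ is singular, the existence of $M$
forces $T$ to be $\lambda$-stable \cite[Ch.~VIII]{sh}. In that case Melles and
Shelah \cite{ms} proved (1), except when $\mu<\lambda<2^{\mu}$ for a strong limit
$\mu\ge\aleph_0$ of countable cofinality. We need these cardinals too, and we need
(2) even for ${\mathbb C}$, as the continuum may be singular. Both parts are
therefore proved for $\lambda$-stable $T$ in \S\ref{index}.

Proposition \ref{small} does not distinguish finite sets from infinite ones. For
instance, in $\Aut({\mathbb C})$ the stabilizer of any countable set has index at
most $2^{\aleph_0}$. Making this distinction is the content of Theorem \ref{main}.

\section{Subgroups generated by two stabilizers} \label{generation}
Small sets are identified with tuples enumerating them.

\begin{lemma} \label{three} Let $B,B^*,C$ be small. If $\tp(B^*/B)$ extends to a
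$G_C$-invariant type $p$ over $M$ then $G_C\subseteq G_BG_{B^*}G_B$. \end{lemma}
\begin{proof} Let $g\in G_C$. Choose $u\in G_B$ such that $uB^*$ realizes the
restriction of $p$ to $B\cup gB$. By invariance, $B$ and $gB$ have the same type
over $uB^*$. Hence $g\in G_{uB^*}G_B=uG_{B^*}u^{-1}G_B$. \end{proof}

The lemma applies if $C$ is a submodel in which $\tp(B^*/B)$ is finitely
satisfiable. It also applies if $T$ is stable, $C$ is a submodel or
$C=\overline{C}$, and $B^*$ is independent from $B$ over $C$. Taking for $B,B^*$
two submodels containing $A$ and independent over $\overline{A}$, one gets the
well-known equality
\begin{equation} \label{strong}
G^{\circ}_A=G_{\overline{A}}\quad\mbox{for stable $T$.} \end{equation}

In an arbitrary theory there may be no invariant types over a finite set.
Nevertheless, Hanson \cite{han} showed that $G^{\circ}_A$ is always generated by
the strong automorphisms over two suitable conjugates of any given $B\supseteq A$.
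We need a bound on the length of words. It comes from the fundamental order of
Lascar and Poizat \cite{lp}.

\begin{proposition} \label{five} For any small $A\subseteq B\subset M$ there is
$\tau\in G_A$ such that $W_A\subseteq UVUVU$, where $U=G_B$ and $V=G_{\tau B}$.
\end{proposition}
\begin{proof} Naming the elements of $A$, we may assume that $A=\emptyset$. Let
$x$ be a tuple of variables indexed by $B$. Call a set $\Sigma$ of formulas
$\psi(x,y)$ without parameters {\sl omissible} over $K\preceq M$ if
\begin{equation} \label{omit}
\tp(B)\cup\{\neg\psi(x,m)~|~\psi\in\Sigma,\ \mbox{$m$ a tuple in $K$}\}
\end{equation}
is consistent. This says that $K$ satisfies all sentences
$$\forall y_1\dots y_n\,\exists x\,
\Big(\chi(x)\wedge\bigwedge_i\neg\psi_i(x,y_i)\Big),
\qquad\chi\in\tp(B),\quad\psi_i\in\Sigma.$$
So the property does not depend on $K$, and it has finite character. Fix a maximal
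omissible $\Sigma$, and a complete type $p$ over $M$ containing (\ref{omit}) for
$K=M$.

For any submodel $K$, the formulas having no instance over $K$ in $p$ form an
omissible set containing $\Sigma$. This set is thus equal to $\Sigma$. In other words,
\begin{equation} \label{represent}
\mbox{if $\psi(x,m)\in p$ for some $m$ in $M$ then $\psi(x,m')\in p$ for some $m'$ in $K$.}
\end{equation}

Choose $\tau\in G$ such that $\tau B$ realizes $p|B$. Let $g\in G_K$ for a
submodel $K$. There is $u\in U$ such that $u\tau B$ realizes $p|(B\cup K)$. By
(\ref{represent}), the type $\tp(B/u\tau B)$ is finitely satisfiable in $K$.
Extend it to a complete type over $u\tau B\cup B\cup gB$ which is still finitely
satisfiable in $K$. This extension is realized by $vB$ for some
$v\in G_{u\tau B}=uVu^{-1}$.

As $g$ fixes $K$, no formula $\psi(z,B)\wedge\neg\psi(z,gB)$ has a solution in
$K$. Therefore $B$ and $gB$ have the same type over $vB$, and
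$g\in vUv^{-1}U\subseteq UVUVU$. \end{proof}

\begin{corollary} \label{connected} Let $K$ be a submodel and $H$ be a subgroup of
$G_K$. Then $H=G_K$ in each of the following cases: \begin{enumerate}
\item $H$ is normal in $G_K$ and contains $G_B$ for a small $B\supseteq K$;
\item the index of $H$ in $G_K$ is less than $\lambda$. \end{enumerate}
\end{corollary}
\begin{proof} (1) is Proposition \ref{five} for $A=K$.

(2) By Proposition \ref{small} (1), applied with the elements of $K$ named,
$H\supseteq G_B$ for a small $B\supseteq K$. Let $p$ be an extension of
$\tp(B/K)$ to $M$, finitely satisfiable in $K$. Choose $g_j\in G_K$, $j<\lambda$,
such that $g_jB$ realizes the restriction of $p$ to $K\cup\bigcup_{i<j}g_iB$. For
some $i<j$ the element $\sigma=g_i^{-1}g_j$ lies in $H$. Then $H$ contains $G_B$
and $G_{\sigma B}$, and $\tp(\sigma B/B)$ is finitely satisfiable in $K$. Apply
Lemma \ref{three}. \end{proof}

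\section{Stabilizers of finite sets} \label{finite}
In the setting of Theorem \ref{main}, let $G$ act on $M'$ via $\varphi$. For
subsets $A$ of $M'$ the groups $G_A$ and $G^{\circ}_A$ are defined by this action.

\begin{lemma} \label{card} $|M'|=\lambda$. \end{lemma}
\begin{proof} If $|M'|<\lambda$ then, by Corollary \ref{connected} (2), the group
$G_K\neq 1$ acts trivially on $M'$ for any submodel $K$ of $M$. This is absurd.
The case $|M'|>\lambda$ is symmetric. \end{proof}

The next lemma is the main step. In it, subsets of $M'$ may contain imaginaries.

\begin{lemma} \label{compact} Let $x'$ be a finite tuple in $M'$, and $N\subset M$
be small. Suppose that for each finite $c\subseteq N$ we are given small sets
$B_c\subset M$, $B'_c\subset M'$ and a normal subgroup $H_c$ of $G_c$ such that
$$G_{B_c}\subseteq G_{B'_c}\subseteq H_c,\qquad\sum_c|B'_c|<\lambda,\qquad
\bigcap_cH_c\subseteq G_{x'}.$$
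Then $G^{\circ}_c\subseteq G_{x'}$ for some finite $c\subseteq N$. \end{lemma}
\begin{proof} We may assume that $c\subseteq B_c$. Let $\tau_c\in G_c$ be given by
Proposition \ref{five} for the pair $c\subseteq B_c$. Set $B''_c=\tau_cB'_c$ and
$$Z_c:=G_{B'_c}G_{B''_c}G_{B'_c}G_{B''_c}G_{B'_c}.$$
Then $W_c\subseteq Z_c\subseteq H_c$, since $\tau_c$ normalizes $H_c$.

Let $d$ enumerate the small set $x'\cup\bigcup_c(B'_c\cup B''_c)$. Consider the
following condition $\pi_c(e)$ on a tuple $e$ in $M'$: there are tuples
$d=d_0,d_1,\dots,d_5=e$ such that $d_{i-1}$ and $d_i$ have the same type over
$B'_c$ for odd $i$, and over $B''_c$ for even $i$. By saturation of $M'$, this
condition is a partial type over $d$. It holds precisely when $e\in Z_cd$. As
$Z_cG_d=Z_c$, we get
$$g\in Z_c\quad\Longleftrightarrow\quad\pi_c(gd).$$

Suppose that the lemma fails. Then for each $c$ there is $g_c\in W_c$ with
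$g_cx'\neq x'$. For any $b\subseteq c$ one has $g_c\in W_b\subseteq Z_b$. So the
tuples $g_cd$ show that the union of all $\pi_c(e)$ is consistent with the formula
saying that the coordinates of $e$ corresponding to $x'$ do not form the tuple
$x'$. A realization of this type in $M'$ has the form $gd$ with $g\in G$. Then $g$
belongs to all $H_c$ and moves $x'$, a contradiction. \end{proof}

\begin{proof}[Proof of Theorem \ref{main}] By symmetry, it suffices to find, for a
finite tuple $x'$ in $M'$, a finite $c\subset M$ with
$G^{\circ}_c\subseteq G^{\circ}_{x'}$. By Lemma \ref{card}, the stabilizer of a
finite tuple in either structure has index at most $\lambda$.

{\it Suppose that $\lambda$ is regular.} By Proposition \ref{small} (1) and
regularity, for any small subset $E$ of one structure there is a small subset
$E^*$ of the other with $G_{E^*}\subseteq G_E$. Lemma \ref{compact}, applied to
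$N=(x')^*$, $H_c=G_c$, $B'_c=c^*$ and $B_c=c^{**}$, gives $c$ with
$G^{\circ}_c\subseteq G_{x'}$.

Let $K\supseteq c$ and $K'\supseteq x'$ be submodels of $M$ and $M'$. As
$G_K\subseteq G_{x'}$, the subgroup $G_K\cap G^{\circ}_{x'}$ is normal in $G_K$.
It contains $G_{K\cup(K')^*}$, so it is $G_K$ by Corollary \ref{connected} (1).
Thus $G^{\circ}_c\subseteq G^{\circ}_{x'}$.

{\it Suppose that $\lambda$ is singular.} Then both theories are stable. By
(\ref{strong}) and Corollary \ref{connected} (2), for a small subset $A$ of either
structure the group $G_{\overline{A}}$ has no proper subgroups of finite index.
Therefore, for a subset $E$ of either structure,
\begin{equation} \label{closure}
G_{\overline{A}}\subseteq G_E\quad\mbox{implies}\quad
G_{\overline{A}}\subseteq G_{\overline{E}}. \end{equation}

For each $y\in M'$ choose a small $S(y)\subset M$ with $G_{S(y)}\subseteq G_y$.
Given $a\in M$, apply Proposition \ref{small} (2) in $M'$ to the subgroup $G_a$ and
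the sets $\{y:|S(y)|\le|\alpha|\}$. We get a small $E'_a\subset M'$ such that
$G_{\overline{E'_a}}\subseteq G_a$ and $E_a:=\bigcup_{y\in E'_a}S(y)$ is small.
Next apply Proposition \ref{small} (2) in $M$ to the subgroup $G_{x'}$ and the sets
$\{a:|E'_a|\le|\alpha|\}$. We get a small $N\subset M$ with
$G_{\overline{N}}\subseteq G_{x'}$ and $\sup_{a\in N}|E'_a|<\lambda$.

For finite $c\subseteq N$ let $B_c$ be a submodel containing $\bigcup_{a\in c}E_a$,
let $B'_c$ be the algebraic closure of $\bigcup_{a\in c}E'_a$, and set
$H_c=G_{\overline{c}}$. By (\ref{closure}), $G_{B_c}\subseteq G_{B'_c}\subseteq H_c$.
Moreover, $\sum_c|B'_c|<\lambda$ and $\bigcap_cH_c=G_{\overline{N}}$. Lemma
\ref{compact} gives $c$ with $G^{\circ}_c\subseteq G_{x'}$. By (\ref{strong}) and
(\ref{closure}), $G^{\circ}_c\subseteq G^{\circ}_{x'}$. \end{proof}

\section{Open subgroups of field automorphism groups} \label{fields}
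Let $F|k$ be as in Theorem \ref{main-fields}. With constants for the elements of
$k$, the field $F$ is a saturated model of a stable theory of cardinality less than
$|F|$, and $G=G_{F|k}$. Let ${\mathcal L}$ be the set of algebraically closed
subfields of $F$ containing $k$ and of finite transcendence degree over $k$. They
are submodels, and the groups $G_{F|L}$, $L\in{\mathcal L}$, form a base of
neighbourhoods of $1$ for Lascar's topology.

In characteristic zero and countable transcendence degree the next statement is
contained in \cite[Proposition 2.6]{max}; see also \cite{el}. We give the argument
by fields of definition, familiar to model theorists, which works in general.

\begin{lemma} \label{sandwich} Any open subgroup $H$ of $G$ contains $G_{F|L}$ as
a normal subgroup for some $L\in{\mathcal L}$. \end{lemma}
\begin{proof} Choose $L\in{\mathcal L}$ of minimal transcendence degree with
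$G_{F|L}\subseteq H$. For a finite tuple $a$ and a subfield $E$ write $\delta(a/E)$
for $\trdeg(E(a)|E)$. Let $t$ be a transcendence base of $L|k$, and let $n$ be the
maximum of $\delta(ht/L)$ over $h\in H$.

Let $g\in H$. Take $h\in H$ attaining the maximum. Multiplying $h$ on the left by
an element of $G_{F|L}$, we may assume that $\delta(ht/L\cdot gL)=n$. Then
$$n=\delta(ht/L\cdot gL)\le\delta(ht/gL)=\delta(g^{-1}ht/L)\le n.$$
So the locus of $ht$ over the algebraic closure of $L\cdot gL$ is defined both over
$L$ and over $gL$. Its smallest field of definition therefore lies in
$L_0=L\cap gL$. This means that $hL$ is independent from $L$ over $L_0$.

As $H$ contains $G_{F|L}$ and $G_{F|hL}$, it contains $G_{F|L_0}$ by Lemma
\ref{three}. By minimality $L_0=L$, and hence $gL=L$. \end{proof}

\begin{corollary} \label{recognize} The groups $G_{F|L}$, $L\in{\mathcal L}$, are
exactly the open subgroups of $G$ without proper open normal subgroups.
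\end{corollary}
\begin{proof} Combine Lemma \ref{sandwich} with Corollary \ref{connected} (1).
\end{proof}

The {\sl geometry} of $F|k$ is the set of $L\in{\mathcal L}$ of transcendence degree
one over $k$, with the relation of algebraic dependence. We use the theorem of
Evans and Hrushovski \cite{eh}, in the form of \cite[Theorem 4.2]{gis}. For
algebraically closed $F,F'$ of transcendence degree at least $5$ over $k,k'$ it
asserts the following.
\begin{itemize}
\item Any isomorphism between the geometries of $F|k$ and $F'|k'$ is induced by a
field isomorphism $F\to F'$ taking $\overline{k}$ onto $\overline{k'}$.
\item An automorphism of $F$ preserving $\overline{k}$ and acting trivially on the
geometry is the identity in characteristic zero, and a power of the Frobenius
automorphism ${\rm Fr}$ otherwise.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{main-fields}] Let $\varphi$ be the given
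isomorphism. By Theorem \ref{main} and Corollary \ref{recognize}, there is an
isomorphism of ordered sets ${\mathcal L}\to{\mathcal L}'$, $L\mapsto L'$, with
$\varphi(G_{F|L})=G_{F'|L'}$. Clearly, $(gL)'=\varphi(g)L'$. It preserves atoms and
joins, so it gives an isomorphism of the geometries. Let $\vartheta:F\to F'$ induce
the latter.

For any $g\in G$ the automorphism $g^{-1}\vartheta^{-1}\varphi(g)\vartheta$ acts
trivially on the geometry. In characteristic zero it is thus the identity.
Otherwise it equals ${\rm Fr}^{\chi(g)}$, and $\chi:G\to{\mathbb Z}$ is a
homomorphism, since ${\rm Fr}$ is central in $\Aut(F)$.

By Corollary \ref{connected} (2), $\chi$ factors through the profinite group
$G_{\overline{k}|k}$. Each element of a profinite group lies in a homomorphic image
of $\widehat{{\mathbb Z}}={\mathbb Z}_2\times\prod_{\ell\neq 2}{\mathbb Z}_{\ell}$.
The first factor is $3$-divisible and the second is $2$-divisible, so $\chi=0$.

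Thus $\varphi(g)=\vartheta g\vartheta^{-1}$. Consequently $\vartheta$ identifies the
fixed fields of the two groups, which are the perfect closures of $k$ and $k'$.
Finally, an automorphism of $F$ centralizing $G$ preserves the fixed field $L$ of
each $G_{F|L}$, which gives the uniqueness. \end{proof}

{\it Question.} Does Theorem \ref{main-fields} hold for all extensions of infinite
transcendence degree? The proof above says nothing when $|k|=|F|$.

\section{Subgroups of small index} \label{index}
In this section $T$ is $\lambda$-stable, and we prove Proposition \ref{small}. Of
the preceding results only Lemma \ref{three} and (\ref{strong}) are used. We first
treat one concrete group $\Pi$, and then let $\Pi$ act on $M$.

Let $\kappa$ be the least cardinal with $\lambda^{\kappa}>\lambda$. By
$\lambda$-stability, any $1$-type does not fork over some subset of its domain of
cardinality less than $\kappa$ \cite[Ch.~III]{sh}. We write $X\ind{A}Y$ for
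independence over $A$. The following rule is a standard consequence of symmetry,
transitivity and finite character.

\begin{itemize}
\item[(F)] Suppose that $A,X_i\subseteq E$, that the family $(Y_i)$ is independent
over $E$, and that $Y_i\ind{AX_i}E$ for all $i$. Then $Y_J\ind{AX_J}E$ for any set
$J$ of indices, where $X_J,Y_J$ denote the unions over $J$. If, moreover, $(X_i)$ is
independent over $A$ then so is $(X_iY_i)$.
\end{itemize}

There are $\lambda^+$ functions $f_{\eta}:\lambda\to\lambda$ which are
{\sl eventually different}, i.e. any two of them differ at all large arguments.
Indeed, list the functions already chosen in a sequence of length at most
$\lambda$, and let $f_{\eta}(\xi)$ avoid the values at $\xi$ of the first $\xi$ of
them.

\subsection{A cartesian power}
\begin{lemma} \label{group} There is a left-orderable group $D$ of cardinality
$\lambda$ such that \begin{enumerate}
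\item $D$ contains the restricted direct product of $\lambda$ free groups of rank
$\lambda$;
\item for any $g\neq 1$, each element of $D$ is a product of conjugates of
$g,g^{-1},g,g^{-1}$, in this order. \end{enumerate} \end{lemma}
\begin{proof} The group $Q$ described in (1) is left-orderable. Order the field
$R={\mathbb Q}(x_q~|~q\in Q)$ so that $x_q$ exceeds all elements of
${\mathbb Q}(x_r~|~r<q)$. Let $\Gamma$ be the group of order-preserving permutations
of $R$ with bounded support. It is left-orderable. It contains $Q$, which acts
faithfully on the interval $(0,1)$ of $R$ and is extended by the identity. By the
L\"owenheim--Skolem theorem, it suffices to check (2) for $\Gamma$. This is
Anderson's argument \cite{and}.

Let $f\in\Gamma$ be supported in $[r,s]$, and take $t\in\Gamma$ with $t(r)>s$. The
elements $t^nft^{-n}$, $n\ge 0$, are supported in disjoint intervals inside the
support of $t$. Their product $\tilde f$ lies in $\Gamma$, and $f=[\tilde f,t]$.

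Choose an open interval $J$ with $gJ\cap J=\emptyset$. A piecewise linear element of
$\Gamma$ conjugates $\tilde f,t$ to elements $a,b$ supported in $J$. Then
$[a,b]=[[a,g],b]$ has the required form. \end{proof}

Set $\Pi=D^{\lambda}$. For $J\subseteq\lambda$ let $\Pi_J$ be the subgroup of
elements trivial outside $J$. By Lemma \ref{group} (2),
\begin{equation} \label{normal} \begin{array}{c}
\mbox{if $g(\xi)\neq 1$ for all $\xi\in J$ then any subgroup}\\
\mbox{containing $g$ and normalized by $\Pi_J$ contains $\Pi_J$.}
\end{array} \end{equation}
The next proof combines an observation of McKenzie \cite{mck} with a diagonal
argument as in \cite{dnt}.

\begin{lemma} \label{tail} Any subgroup $H$ of $\Pi$ of index at most $\lambda$
contains $\Pi_{[\alpha,\lambda)}$ for some $\alpha<\lambda$. \end{lemma}
\begin{proof} McKenzie's observation is this. Let $x_i,y_i$, $i\in I$, be
permutations of a set $\Omega$, such that those with distinct indices commute. If
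$I$ is infinite and $|I|>|\Omega|$ then some $[x_i,y_i]$ is trivial. Indeed, let
$\omega\in\Omega$. If the pair $(x_i\omega,y_i\omega)$ also occurs for two further
indices $j,l$ then $[x_i,y_i]=[x_j^{-1}x_i,y_l^{-1}y_i]$ fixes $\omega$. So at most
$2|\Omega|^3$ of the commutators are non-trivial.

Fix non-commuting elements $x_{\gamma},y_{\gamma}$ in the $\gamma$-th free group
of Lemma \ref{group} (1), for each $\gamma<\lambda$. We draw two consequences.

(a) {\it No $\Pi_J$ has a proper subgroup of index less than $\lambda$.} Apply the
observation to the constant functions with values $x_{\gamma},y_{\gamma}$, acting
on the cosets. Then apply (\ref{normal}) to the kernel of the action.

(b) {\it If $H$ contains $\Pi_{[\alpha,\beta)}$ for all $\beta<\lambda$ then it
contains $\Pi_{[\alpha,\lambda)}$.} The groups $\Pi_{[\alpha,\beta)}$ are normal,
so they act trivially on $\Pi/H$. Hence the observation applies to the $\lambda^+$
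pairs $(x_{f_{\eta}(\xi)})_{\xi\ge\alpha}$, $(y_{f_{\eta}(\xi)})_{\xi\ge\alpha}$
acting on $\Pi/H$. Again apply (\ref{normal}) to the kernel.

Suppose that the lemma fails, and let $\nu$ be the cofinality of $\lambda$. By (b),
there is a continuous increasing cofinal sequence $(\alpha_i)_{i<\nu}$ in $\lambda$,
with $\alpha_0=0$, such that $H$ contains no $\Pi_{J_i}$, where
$J_i=[\alpha_i,\alpha_{i+1})$. Partition $\lambda$ into unbounded sets $R_r$,
$r<\nu$, each of which is a union of some $J_i$'s.

We claim that $H$ projects onto some $\Pi_{R_r}$. Otherwise, by (a), each
projection has index at least $\lambda$. List the cosets of $H$ as $g_{\gamma}H$,
$\gamma<\lambda$. Choose $g\in\Pi$ whose $R_r$-component, for each $r$, is outside
the projections of the $g_{\gamma}H$ with $\gamma<\alpha_r$. Then $g$ lies in no
coset, which is absurd.

So let $H$ project onto $\Pi_R$, $R=R_r$. Then $H\cap\Pi_R$ is normal in $\Pi_R$.
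Two of the $\lambda^+$ elements $(x_{f_{\eta}(\xi)})_{\xi\in R}$ lie in the same
coset of $H$. Thus $H\cap\Pi_R$ contains an element which is non-trivial at all
large $\xi\in R$. By (\ref{normal}), $H$ contains some $\Pi_{J_i}$, a
contradiction. \end{proof}

\subsection{Actions of $\Pi$ on models}
A {\sl $\Pi$-model} is a model $P$ of $T$ with $|P|\le\lambda$, equipped with
Skolem functions and with an action of $\Pi$ by automorphisms respecting them. It
has {\sl level} $\xi$ if each element is fixed by $\Pi_{\lambda\smallsetminus S}$
for some $S\subseteq\xi$ with $|S|<\kappa$. Extensions of $\Pi$-models respect the
Skolem functions and the action. Types and independence always refer to the
language of $T$.

To extend actions we use Gaifman's iterated ultrapowers \cite{gai}. They play the
part that iterated Puiseux series have in \cite[\S3]{max}.

\begin{lemma} \label{ultra} Let $P$ be a $\Pi$-model of level $\xi+1$ and $p$ be a
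complete type over $P$ in a small number of variables. There is an extension $P'$
of $P$, of level $\xi+1$, containing a realization $c$ of $p$ with the following
property. If the elements of a subset $\Phi\subset\Pi$ have pairwise distinct
$\xi$-coordinates then $(gc)_{g\in\Phi}$ is independent over $P$. \end{lemma}
\begin{proof} First let $p$ be a $1$-type. Choose $S\subseteq\xi+1$, with
$\xi\in S$ and $|S|<\kappa$, such that $p$ does not fork over the set $X$ of points
fixed by $\Pi_{\lambda\smallsetminus S}$. This is possible, as $\kappa$ is regular.
The set $X$ is closed under the Skolem functions, so $X\preceq P$, and $p$ is
finitely satisfiable in $X$. Let ${\mathcal U}$ be an ultrafilter on $X$ containing
the traces of all formulas of $p$.

The group $Q=D^S$ has cardinality $\lambda$. Give it the lexicographic left order,
and denote by $\bar g\in Q$ the image of $g\in\Pi$. Consider the functions
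$f:X^Q\to P$ depending on finitely many coordinates. If $f_1,\dots,f_m$ depend on
the coordinates $q_1<\dots<q_n$, declare $\psi(f_1,\dots,f_m)$ to be true when
$$({\mathcal U}x_{q_1})\dots({\mathcal U}x_{q_n})\quad
P\models\psi(f_1(x),\dots,f_m(x)).$$
Here $({\mathcal U}x)$ means `for ${\mathcal U}$-almost all $x$'. By \L o\'s's
theorem this defines, modulo equality, an elementary extension of $P$ with its
Skolem functions. Since left translations preserve the order of $Q$, the formula
$$(gf)(x)=g\big(f((x_{\bar gq})_{q\in Q})\big)$$
extends the action of $\Pi$ to it.

The coordinate function $c(x)=x_1$ realizes $p$ and is fixed by
$\Pi_{\lambda\smallsetminus S}$. So the Skolem hull $P'$ of $P\cup\Pi c$ is a
$\Pi$-model of level $\xi+1$. The function $gc$ depends only on $x_{\bar g}$. If
$\bar g_1<\dots<\bar g_n$ then the type of $g_1c$ over $P\cup\{g_2c,\dots,g_nc\}$
is finitely satisfiable in $P$: give the outermost variable a suitable value. This
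proves the independence.

In general, realize the variables one after another along a continuous chain of
$\Pi$-models $P_t$. At the step $t$ use a non-forking extension to $P_t$ of the
type prescribed for $c_t$ over $P\cup c_{<t}$. By (F) and induction on $t$, the
family $(gc_{<t})_{g\in\Phi}$ is independent over $P$. \end{proof}

\begin{proof}[Proof that {\rm (1)} implies {\rm (2)} in Proposition \ref{small}]
Let $G_B\subseteq H$ with $B$ small. Let $b_{\alpha}$ enumerate
$B\cap X_{\alpha}\smallsetminus\bigcup_{\beta<\alpha}X_{\beta}$, and set
$b=(b_{\alpha})_{\alpha<\lambda}$. Start with a trivial action on some model $P_0$.
Lemma \ref{ultra} gives a continuous chain of $\Pi$-models $P_{\alpha}$ of level
$\alpha$, and tuples $c_{\alpha}$ in $P_{\alpha+1}$, such that $c=(c_{\alpha})$ has
the type of $b$ and
$$c_{\alpha}\ind{c_{<\alpha}}P_{\alpha},\qquad
c_{\alpha}\ind{P_{\alpha}}gc_{\alpha}\quad\mbox{whenever $g(\alpha)\neq 1$.}$$
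Suppose that $g(\beta)\neq 1$ for all $\beta\ge\alpha$. Then
$c\ind{P_{\alpha}}gc$, by (F) and induction. Also $c\ind{c_{<\alpha}}P_{\alpha}$.
Hence $c\ind{c_{<\alpha}}gc$.

The union of the $P_{\alpha}$ has cardinality at most $\lambda$, so we may embed it
elementarily into $M$. For each $g\in\Pi$ choose $\sigma_g\in G$ with
$\sigma_gb=gc$. Among $\lambda^+$ eventually different elements of $\Pi$ there are
two, $g$ and $g'$, such that $\sigma=\sigma_g^{-1}\sigma_{g'}\in H$. The pair
$(b,\sigma b)$ has the type of $(c,g^{-1}g'c)$, so $B\ind{b_{<\alpha}}\sigma B$ for
some $\alpha$. As $H$ contains $G_B$ and $G_{\sigma B}$, it contains
$G^{\circ}_{b_{<\alpha}}$, by Lemma \ref{three} and (\ref{strong}). \end{proof}

\subsection{Products of three actions}
Let $d_{\alpha}\in D$, $\alpha<\lambda$, be a basis of a free subgroup. Define
$s_{\alpha}\in\Pi_{[\alpha,\lambda)}$ by $s_{\alpha}(\xi)=d_{\alpha}$ for
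$\xi\ge\alpha$. Note that $s_{\alpha}$ acts trivially on $\Pi$-models of level
$\alpha$.

A {\sl chart} of level $\xi$ on a submodel $A$, where $|A|\le|\xi|+|T|$, is an
elementary embedding $j$ of $A$ into a $\Pi$-model $P$ of level $\xi$ such that
$s_{\alpha}(jA)=jA$ for all $\alpha$. It makes the $s_{\alpha}$ act on $A$. To
extend a chart is to enlarge $A$, $P$ and $j$. An extension $(A',P',j')$ can be
{\sl moved} by any $\sigma\in G_A$ to the extension $(\sigma A',P',j'\sigma^{-1})$.

For the next three lemmas fix $\xi<\lambda$ and set $\theta=|\xi|+|T|$. All charts
have level $\xi+1$, and the indices $\alpha,\beta$ are at most $\xi$. The group
$\Phi$ generated by these $s_{\alpha}$ is free on them, and it embeds into the
$\xi$-th factor of $\Pi$.

\begin{lemma} \label{chart} Let $(A,P,j)$ be a chart, and let $B\subset M$ and
$Y\subseteq P$ have cardinality at most $\theta$. There is an extension
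$(A',P',j')$ such that $B\subseteq A'$, $Y\subseteq j'A'$, and $(wB)_{w\in\Phi}$ is
independent over $A$. \end{lemma}
\begin{proof} Apply Lemma \ref{ultra} to the non-forking extension of
$j(\tp(B/A))$ to $P$. As $jA$ is $\Phi$-invariant, $wc\ind{jA}P$ for all
$w\in\Phi$. By (F), the family $(wc)$ is independent over $jA$. Embed the Skolem
hull of $jA\cup\Phi(c\cup Y)$ elementarily into $M$, extending $j^{-1}$ and
$c\mapsto B$. Let $j'$ be the inverse of this embedding. \end{proof}

A {\sl map} will mean an elementary bijection between submodels of cardinality at
most $\theta$. Let $e_{\alpha}\subseteq f_{\alpha}$ be maps, and set
$Z=\bigcup_{\beta}(\dom f_{\beta}\cup\im e_{\beta})$. We call $(f_{\alpha})$ a
{\sl free extension} of $(e_{\alpha})$ if
$$\im f_{\alpha}\ind{\im e_{\alpha}}Z\cup\bigcup_{\beta\neq\alpha}\im f_{\beta}
\qquad\mbox{for all $\alpha$.}$$
As usual, it suffices to check this with $\beta<\alpha$ in place of
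$\beta\neq\alpha$. Types over submodels are stationary. Hence, if $(f'_{\alpha})$
is another free extension with the same domains then there is $\sigma\in G_Z$ with
$f'_{\alpha}=\sigma f_{\alpha}$ for all $\alpha$.

\begin{lemma} \label{two-steps} Given a chart on $A$, let $(f_{\alpha})$ be a free
extension of $(s_{\alpha}^{-1}|_A)$, and $(g_{\alpha})$ be a free extension of
$(f_{\alpha}^{-1})$. Then the chart has an extension in which $s_{\alpha}$ extends
$g_{\alpha}$ for all $\alpha$. \end{lemma}
\begin{proof} Set $B_{\alpha}=\dom f_{\alpha}$, and
$$B=\bigcup_{\alpha}B_{\alpha},\qquad E=B\cup\bigcup_{\alpha}\im f_{\alpha},
\qquad C=B\cup\bigcup_{\alpha}\dom g_{\alpha}.$$
Thus $A\subseteq B\subseteq E\subseteq C$. Extend the chart to $A_1\supseteq B$ so
that $(wB)_{w\in\Phi}$ is independent over $A$. Then
$(s_{\alpha}^{-1}|_{B_{\alpha}})$ is a free extension of $(s_{\alpha}^{-1}|_A)$.
After a move by an element of $G_B$ it coincides with $(f_{\alpha})$. After a
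further move by an element of $G_E$ we have $A_1\ind{E}C$. Now extend the chart to
$A_2\supseteq C$ so that $(wC)_{w\in\Phi}$ is independent over $A_1$.

Fix $\alpha$. Set $R=E\cup\bigcup_{\beta\neq\alpha}s_{\beta}E$ and
$W=C\cup\bigcup_{\beta\neq\alpha}s_{\beta}C$. We have $wC\ind{wE}A_1$ for all $w$.
Therefore, by transitivity and (F),
\begin{equation} \label{indep}
s_{\alpha}C\ind{s_{\alpha}E}W\qquad\mbox{and}\qquad W\ind{R}A_1. \end{equation}

Write $s_{\alpha}E=B_{\alpha}\cup E_{\alpha}$, where
$E_{\alpha}=s_{\alpha}B\cup\bigcup_{\beta\neq\alpha}s_{\alpha}s_{\beta}^{-1}B_{\beta}$.
The set $E_{\alpha}$ is covered by translates $wB$ with reduced words $w$ beginning
with the letter $s_{\alpha}$, and $R$ is covered by the other translates. So
$E_{\alpha}\ind{A}R$. The second relation in (\ref{indep}) gives
$E_{\alpha}\ind{A}W$, whence $s_{\alpha}E\ind{B_{\alpha}}W$. The first one now gives
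$s_{\alpha}C\ind{B_{\alpha}}W$.

Thus $(s_{\alpha}|_{\dom g_{\alpha}})$ is a free extension of $(f_{\alpha}^{-1})$.
After a move by an element of $G_C$ it coincides with $(g_{\alpha})$. \end{proof}

Given three charts, indexed by $i\in{\mathbb Z}/3$, we write $s^{(i)}_{\alpha}$ for
the action of $s_{\alpha}$ in the $i$-th one.

\begin{lemma} \label{triangle} Let $h_{\alpha}\in G$, and suppose that three charts
$(N,P_i,j_i)$ on the same submodel $N$ satisfy
\begin{equation} \label{relation}
h_{\alpha}|_N=s^{(2)}_{\alpha}s^{(1)}_{\alpha}s^{(0)}_{\alpha}
\end{equation}
for all $\alpha$. Let $m\in M$, and let $Y_i\subseteq P_i$ have cardinality at most
$\theta$. Then the charts extend to a common submodel $N^+\ni m$, so that
{\rm (\ref{relation})} holds on $N^+$ and $Y_i$ lies in the image of the $i$-th
chart. \end{lemma}
\begin{proof} Set $k_{0,\alpha}=k_{1,\alpha}=1$ and $k_{2,\alpha}=h_{\alpha}$. We
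extend the charts in turn, in $\omega$ steps. Along with them we extend maps
$$u_{i,\alpha}:X_{i,\alpha}\to X_{i+1,\alpha}\qquad\mbox{with}\qquad
u_{2,\alpha}u_{1,\alpha}u_{0,\alpha}={\rm id}.$$
Write $t_{i,\alpha}=k_{i,\alpha}u_{i,\alpha}$. Initially $X_{i,\alpha}=N$ and
$t_{i,\alpha}=s^{(i)}_{\alpha}$.

Consider the step $n$, and let $i=n\bmod 3$. We assume that the family
$(t_{i,\alpha})_{\alpha}$ is obtained from the action in the $i$-th chart by a free
extension of the inverses, followed by a free extension. Either of them may be
trivial. By Lemmas \ref{two-steps} and \ref{chart}, the $i$-th chart extends to a
submodel $A$ such that $s^{(i)}_{\alpha}\supseteq t_{i,\alpha}$ and the image of $A$
contains $Y_i$. We may also arrange that $A$ contains $m$, all current
$X_{l,\beta}$, and the domains of the other two charts.

Replace $t_{i,\alpha}$ by $s^{(i)}_{\alpha}|_A$. Now $X_{i,\alpha}=A$ and
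$X_{i+1,\alpha}=k_{i,\alpha}^{-1}A$. Extend $u_{i+1,\alpha}$ to the new
$X_{i+1,\alpha}$, by recursion on $\alpha$, as follows. Let $Z_{\alpha}$ be the
closure, under all $h_{\beta}^{\pm 1}$, of the union of $A$ and the new sets
$X_{i+2,\gamma}$ for $\gamma<\alpha$. It has cardinality at most $\theta$. Choose
the new image $X_{i+2,\alpha}$ independent from $Z_{\alpha}$ over the old one.
Finally, set $u_{i+2,\alpha}=(u_{i+1,\alpha}u_{i,\alpha})^{-1}$.

Since $Z_{\alpha}$ is invariant under all $k_{l,\beta}$, both new families
$(t_{i+1,\alpha})_{\alpha}$ and $(t_{i+2,\alpha}^{-1})_{\alpha}$ are free extensions
of the old ones. So, after the turn of the index $i$, the next step freely extends
$(t_{i,\alpha}^{-1})$, and the step after it freely extends $(t_{i,\alpha})$. This
verifies our assumption at every step.

The domains of the three charts, and the sets $X_{i,\alpha}$, increase to the same
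submodel $N^+$. On it $t_{i,\alpha}=s^{(i)}_{\alpha}$ and
$t_{2,\alpha}t_{1,\alpha}t_{0,\alpha}=h_{\alpha}$. \end{proof}

\begin{proof}[Proof of Proposition \ref{small} {\rm (1)}] Suppose that $H$ contains
no $G_B$ with $B$ small. We construct a continuous chain of submodels $M_{\xi}$,
$\xi<\lambda$, three continuous chains of charts $(M_{\xi},P_{i,\xi},j_{i,\xi})$ of
level $\xi$, and elements $h_{\xi}\in G_{M_{\xi}}\smallsetminus H$, such that
(\ref{relation}) holds on $M_{\xi}$ for all $\alpha<\xi$.

Start with trivial actions on a submodel $M_0$ of cardinality $|T|$, and take
unions at limit stages. Enumerate $M$ as $(m_{\xi})_{\xi<\lambda}$. Enumerate each
$P_{i,\xi}$, when it appears, as $(p_{i,\xi,\zeta})_{\zeta<\lambda}$, with
repetitions allowed.

Given $M_{\xi}$, choose any $h_{\xi}\in G_{M_{\xi}}\smallsetminus H$. Then
(\ref{relation}) holds on $M_{\xi}$ for $\alpha=\xi$ as well, both sides being the
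identity. Lemma \ref{triangle}, with $m=m_{\xi}$ and
$Y_i=\{p_{i,\eta,\zeta}~|~\eta,\zeta\le\xi\}$, gives the stage $\xi+1$.

In the end the $i$-th chain identifies $M$ with $\bigcup_{\xi}P_{i,\xi}$. We obtain
three homomorphisms $\rho_i:\Pi\to G$ with
$$h_{\alpha}=\rho_2(s_{\alpha})\rho_1(s_{\alpha})\rho_0(s_{\alpha})
\qquad\mbox{for all $\alpha<\lambda$.}$$
The subgroup $\bigcap_i\rho_i^{-1}(H)$ has index at most $\lambda$ in $\Pi$. By
Lemma \ref{tail} it contains some $s_{\alpha}$. Then $h_{\alpha}\in H$, a
contradiction. \end{proof}

\end{document}
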